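\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Smooth implosion for Van der Waals gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a smooth Euler flow of a Van der Waals gas can reach the maximal density in finite time, before any shock appears. This holds in every dimension $d\ge2$ and for every adiabatic exponent $\gamma>1$. The data are smooth, free of vacuum and constant outside a ball. Pressure, temperature and velocity become infinite at a single point. Up to finitely many directions, the singularity is stable under perturbations without symmetry, carrying vorticity and entropy. It is governed by a quasilinear wave equation, for which we construct infinitely many analytic self-similar profiles.

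\medskip
\noindent\textit{2020 Mathematics Subject Classification:} 35Q31, 35B44, 35C06, 76N10.
\end{abstract}

\section{Introduction}

This paper deals with the way in which a smooth solution of the compressible Euler equations ceases to exist, when the gas is not perfect.

For perfect polytropic gases, D.~Serre \cite{Se} and M.~Grassin \cite{Gr} constructed global expanding solutions, and T.~C.~Sideris \cite{Si} gave conditions forcing breakdown. The usual singularity is a shock, at which the unknowns stay bounded. F.~Merle, P.~Rapha\"el, I.~Rodnianski \& J.~Szeftel \cite{M1,M2} discovered that smooth data can also \emph{implode}, the density becoming infinite. Their result was extended to other exponents in \cite{BCG,SW}, to non-radial flows in \cite{CGSS}, and to non-isentropic flows in \cite{CSV,LZ}.

All these implosions rely on the scale invariance of the perfect gas law, and they drive the gas to densities where this law is no longer valid. The classical correction is the Van der Waals law
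\begin{equation}\label{vdw}
\Big(p+\frac a{v^2}\Big)(v-b)=\mathfrak R\,\Theta,\qquad a\ge0,\quad b>0,
\end{equation}
relating the pressure $p$, the specific volume $v=1/\rho$ and the temperature $\Theta$. With explosions and implosions as a motivation, M.~Mercier \cite{Me} extended Grassin's theorem to this law, with $a=0$. She also showed that $\rho<1/b$ as long as the solution is regular. It is natural to ask whether the covolume prevents implosion, that is, whether $\rho$ stays away from $1/b$ up to the first singularity. This is true for isentropic flows in dimension one, see R.~Bianchini \& C.~Perrin \cite{BP}. In higher dimension, converging shocks have been studied for non-ideal gases \cite{BRB}, but we know of no result for smooth data.

We prove that the covolume does not prevent implosion. The unknown is $V=(p,u,s)$, where $u$ is the velocity and $s$ the entropy, and the state law is written $v=v(p,s)$. We assume:
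\begin{description}
\item[(H1)] $v$ is smooth on an open set $\mathcal O\subset\R^2$, with $v>0$ and $\pt_pv<0$;
\item[(H2)] $\mathcal O$ contains $]p_1,\infty[\,\times\mathcal I$, where $\mathcal I$ is an open interval containing some $s_*$, and on this set
\[
\big|(p\pt_p)^i\pt_s^j\big(v-b-K(s)p^{-1/\gamma}\big)\big|\le C_{ij}\,p^{-1/\gamma-\theta_0}\qquad(i,j\ge0),
\]
with $b>0$, $\gamma>1$, $\theta_0>0$ and $K$ smooth and positive.
\end{description}
The law \eqref{vdw} with constant $c_v>0$ satisfies these hypotheses with $\gamma=1+\mathfrak R/c_v$. We set
\[
q=\frac2{\gamma+1}\in\,]0,1[,\qquad \lambda_*=\sqrt{\frac{d-q}{1-q}},
\]
and we associate with $\lambda>1$ the exponents
\[
\beta=\frac1\lambda,\quad \alpha=(2-q)(1-\beta),\quad \alpha'=(1-q)(1-\beta),\quad \Lambda=\Diag(\alpha,\alpha',\dots,\alpha',0).
\]

\begin{theorem}\label{main}
Let $d\ge2$ and assume \textbf{(H1)}, \textbf{(H2)}. There is a sequence of values $\lambda\in\,]1,\lambda_*[$, tending to $\lambda_*$, for each of which the following holds.
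\begin{enumerate}
\item There is a radial real-analytic profile $\overline W=(\overline P,\overline U,s_*)$ on $\R^d$, with $\overline P>0$ and $\overline U\not\equiv0$, such that
\[
V_T(t,x)=(T-t)^{-\Lambda}\,\overline W\big(x/(T-t)^\beta\big)
\]
extends smoothly to $t=T$, $x\neq0$, with the value
\[
V_\infty(x)=\big(P_\infty|x|^{-\lambda\alpha},\ U_\infty|x|^{-\lambda\alpha'-1}x,\ s_*\big),\qquad P_\infty>0,\ U_\infty\in\R .
\]
\item There are integers $m,N$, a number $\delta>0$ and $\varphi_1,\dots,\varphi_N\in C_c^\infty(\R^d;\R^{d+2})$ with the following property. Let $V^\flat$ be any smooth function on $\R^d\setminus\{0\}$, with $(p^\flat,s^\flat)\in\mathcal O$, equal to $V_\infty$ in a ball centred at $0$ and constant for large $|x|$. Let $\psi$ be a cut-off function supported in this ball and equal to $1$ near $0$. For every small $T>0$ and every $Z\in C_c^\infty(\R^d;\R^{d+2})$ with $\|Z\|_{H^m}\le T$, there are numbers $|a_i|\le CT^\delta$ such that the smooth datum
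\begin{equation}\label{data}
V(0,x)=\psi V_T(0,x)+(1-\psi)V^\flat+Z+T^{-\Lambda}\sum_{i=1}^Na_i\varphi_i(x/T^\beta)
\end{equation}
generates a solution of the Euler equations which is smooth on $([0,T]\times\R^d)\setminus\{(T,0)\}$ and satisfies
\begin{equation}\label{asym}
\big|\ell^\Lambda(V-V_T)(t,x)\big|\le C\ell^\delta\quad\text{for }|x|\le r_1,\qquad \ell=T-t+|x|^\lambda .
\end{equation}
The constants $C,r_1>0$ do not depend on $T$ or $Z$.
\end{enumerate}
In particular, $\|u(t)\|_{L^\infty}\asymp(T-t)^{-\alpha'}$, and near $(T,0)$
\[
p\asymp\ell^{-\alpha},\qquad \frac1b-\rho\asymp\ell^{\alpha/\gamma}.
\]
\end{theorem}

For the law \eqref{vdw}, it follows that $\Theta\asymp\ell^{-2\alpha'}$. The Mach number is $O(\ell^{\alpha/\gamma})$, so this singularity is not a perturbation of those of \cite{M1}. Convection disappears at leading order, and the free volume $v-b$ obeys the wave equation $\pt_t^2(v-b)+C\Delta(v-b)^{-\gamma}=0$.

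The initial density is arbitrary outside a small ball, but near the origin it is already close to $1/b$; we do not know whether a gas that is dilute everywhere can implode. We do not compute $N$. As for perfect gases \cite{CRS}, genuine instabilities are to be expected.

The main difficulty is to find a profile which is smooth across the sonic sphere and decays at infinity. The idea of looking for it near an exponent where the sonic node meets a saddle is due to \cite{M1}. There, and in \cite{KS}, a certain constant $S_\infty$ has to be non-zero; in \cite{M1} this is checked numerically. Our argument needs no such condition. We continue the separatrix of the saddle around the sonic point in the complex plane, as is done for unfolded saddle-nodes in \cite{Gl,RT}. This reduces the problem to a condition on the argument of one complex number, which we control by the Phragm\'en--Lindel\"of principle. To pass from the profile to a solution, we follow the scheme of \cite{M2,BCG,CGSS}: truncation with damping, dissipativity at high order, and Brouwer's theorem.

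Section \ref{s2} collects the properties of the state law and derives the limit system. Theorem \ref{main} is proved in Section \ref{s3}, with the help of several lemmas whose proofs are postponed to Section \ref{s4}.

\section{Thermodynamics and first properties}\label{s2}

\subsection{Conservation laws}

For regular solutions, the conservation of mass, momentum and energy takes the form (see \cite[Section 2]{Me})
\begin{equation}\label{euler}
\left\{\begin{aligned}
(\pt_t+u\cdot\nabla)p+B(p,s)\dv u&=0,\\
(\pt_t+u\cdot\nabla)u+v(p,s)\nabla p&=0,\\
(\pt_t+u\cdot\nabla)s&=0,
\end{aligned}\right.
\end{equation}
where $B=-v/\pt_pv$. The sound speed is $c=\sqrt{vB}$.

\subsection{State law}

Consider a law
\[
p=\pi_0(v,s)(v-b)^{-\gamma}-\pi_1(v,s),\qquad\gamma>1,
\]
where $\pi_0>0$ and $\pi_1$ are smooth near $(b,s_*)$. It can be written $v-b=p^{-1/\gamma}\big(\pi_0/(1+\pi_1/p)\big)^{1/\gamma}$. By the implicit function theorem,
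\[
v=b+p^{-1/\gamma}\Psi(p^{-1/\gamma},p^{-1},s)
\]
for large $p$, with $\Psi$ smooth and positive near $(0,0,s_*)$. Hence \textbf{(H1)} and \textbf{(H2)} hold, with $\theta_0=1/\gamma$.

The law \eqref{vdw} with constant $c_v$ corresponds to $\pi_0=Ce^{s/c_v}$, $\pi_1=a/v^2$. If $\pi_0$ and $\pi_1$ do not depend on $s$, the first two equations of \eqref{euler} decouple. So Theorem \ref{main} also gives isentropic implosions, and it covers the congestion pressure of \cite{BP} and the isothermal Carnahan--Starling law.

From now on, we choose the units and the origin of the entropy so that
\[
b=1,\qquad s_*=0,\qquad K(0)=\gamma .
\]

\subsection{Rescaling and symmetrisation}

Note that $\alpha-\alpha'=1-\beta$, $\alpha/\gamma=q(1-\beta)$ and $\alpha(1+1/\gamma)=2(1-\beta)$. Let $\tau>0$. Then $V$ solves \eqref{euler} if and only if $W=(P,U,s)=\tau^\Lambda V(t_0+\tau t,\tau^\beta\xi)$ solves
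\begin{equation}\label{Etau}
\pt_tW+\sum_jA_j^\tau(W)\pt_jW=0,\qquad
A_j^\tau(W)=\tau^{\alpha/\gamma}U_j\,\mathrm{Id}+
\begin{pmatrix}0&B_\tau\mathbf e_j^{\mathrm T}&0\\ v_\tau\mathbf e_j&0&0\\0&0&0\end{pmatrix},
\end{equation}
where $v_\tau=v(\tau^{-\alpha}P,s)$ and $B_\tau=\tau^{2(1-\beta)}B(\tau^{-\alpha}P,s)$. We extend this notation to $\tau=0$ by
\[
v_0=1,\qquad B_0=\gamma P^{1+1/\gamma}/K(s).
\]

\begin{proposition}\label{sym}
Let $S^\tau=\Diag(1/B_\tau,1/v_\tau,\dots,1/v_\tau,1)$ and $\delta_0=\alpha\min(\theta_0,1/\gamma)<1$. The matrices $S^\tau A^\tau_j$ are symmetric. As $\tau\to0$, the functions $A_j^\tau-A_j^0$, $S^\tau-S^0$ and $\tau\pt_\tau S^\tau$ are $O(\tau^{\delta_0})$, with all their derivatives in $W$, on compact subsets of $\{P>0,\ s\in\mathcal I\}$.
\end{proposition}

\begin{proof}
By \textbf{(H2)}, the functions $v-1$ and $p^{-1-1/\gamma}B-\gamma/K$ are $O(p^{-\delta_0/\alpha})$, locally uniformly in $s$, and so are their images under $(p\pt_p)^i\pt_s^j$. We substitute $p=\tau^{-\alpha}P$.
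\end{proof}

\subsection{Local existence}

We use the classical theory of symmetrisable hyperbolic systems with smooth coefficients, on $\R^d$ or on a torus \cite{Ka,Ma}. Consider a smooth datum, constant outside a compact set, with values in a compact subset of the state space. It generates a unique maximal smooth solution, which depends continuously on it. If the life span is finite, then either the solution leaves every compact subset of the state space, or its gradient is unbounded.

The hypothesis $d\ge2$ cannot be removed. If $d=1$ and $v=v(p)$, the Riemann invariants $u\pm\int^p\sqrt{-\pt_pv}\,dp$ of a smooth solution are constant along characteristics. The integral diverges as $p\to\infty$, because $\gamma>1$. Therefore $p$ stays bounded.

\section{Proof of Theorem \ref{main}}\label{s3}

We begin with the limit system $\tau=0$, which is scale invariant. The complete system is then treated as a perturbation.

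\subsection{Limit case}

The function $V_T$ solves \eqref{Etau} with $\tau=0$ if and only if
\begin{equation}\label{prof}
\alpha\overline P+\beta\xi\cdot\nabla\overline P+\bar c^{\,2}\dv\overline U=0,\qquad
\alpha'\overline U+\beta\xi\cdot\nabla\overline U+\nabla\overline P=0,
\end{equation}
where $\bar c^{\,2}=\overline P^{1+1/\gamma}$, that is, $\overline P=\bar c^{\,2-q}$.

\begin{proposition}\label{profile}
For a sequence of values $\lambda\in\,]1,\lambda_*[$ tending to $\lambda_*$, the system \eqref{prof} has a solution satisfying the first assertion of Theorem \ref{main}. Moreover, there are $c_0,X_0>0$ such that
\begin{equation}\label{rep}
\bar c(\xi)\le c_0|\xi|^{1-\lambda},\qquad X:=1-\frac{\xi\cdot\nabla\bar c}{\bar c}\ge X_0\quad\text{on }\R^d .
\end{equation}
\end{proposition}

\subsubsection{Reduction to a scalar equation}

Let $r=|\xi|$ and $D=r\,d/dr$. We define $X$ as in \eqref{rep}, and $z$, $\zeta$, $h$ by
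\begin{equation}\label{vars}
z=(\beta r/\bar c)^2,\qquad \zeta=1-z,\qquad \overline U=-(2-q)\beta\,h(r)\,\bar c^{\,-q}\,\xi .
\end{equation}
Then $Dz=2Xz$, and \eqref{prof} becomes
\begin{equation}\label{h}
Dh+(d-q+qX)h=\lambda-X,\qquad Dh+\big((1-q)\lambda+qX\big)h=\frac{1-X}z .
\end{equation}
The difference of these two equations is
\begin{equation}\label{kappa}
\kappa h=\lambda-X-\frac{1-X}z,\qquad \kappa=(1-q)(\lambda_*^2-\lambda)>0 .
\end{equation}
It gives $\kappa zDh=\zeta DX+2X(1-X)$. Substituting in the first equation, we see that \eqref{h} is equivalent to \eqref{kappa} together with
\begin{equation}\label{DX}
\zeta DX=G(X)-\zeta F(X),
\end{equation}
where
\begin{align*}
F(X)&=(X-\lambda)\big(qX+(1-q)\lambda\big),\\
G(X)&=F(X)+(X-1)\big((2-q)X-d+q\big)=2X^2-G_1X+(1-q)\lambda^2\eps,
\end{align*}
with
\[
G_1=d+2-2q+(2q-1)\lambda,\qquad \eps=\lambda_*^2/\lambda^2-1 .
\]
Taking $\zeta$ as the variable, we obtain
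\begin{equation}\label{ode}
2\zeta(1-\zeta)XX'=\zeta F(X)-G(X).
\end{equation}
The centre corresponds to $\zeta=1$, the sonic sphere to $\zeta=0$, and spatial infinity to $\zeta=-\infty$. We look for a positive analytic solution on $]-\infty,1]$ with $X(1)=1$.

Let $1\le\lambda\le\lambda_*$. Since $G(0)\ge0$ and $G(1)=F(1)\le0$, the roots of $G$ satisfy $0\le X_-\le1\le X_+$. We have $X_-<1<X_+$ if $\lambda>1$, and $X_->0$ if $\lambda<\lambda_*$. We will also use that $F<0$ on $[0,\lambda[$ and that
\begin{equation}\label{axis}
\zeta F(0)-G(0)=-(1-q)\lambda^2(\zeta+\eps).
\end{equation}
Two solutions play a special role.

\begin{lemma}\label{real}
\begin{enumerate}
\item For $1\le\lambda\le\lambda_*$, equation \eqref{ode} has a positive solution $X_c$ on $]0,1]$ with $X_c(1)=1$, analytic in $(\zeta,\lambda)$ near $]0,1]\times[1,\lambda_*]$. If $\lambda=1$, then $X_c\equiv1$. If $\lambda>1$, then $X_c\to X_-$ as $\zeta\to0^+$.
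\item For $1\le\lambda<\lambda_*$, there is exactly one positive solution $X_s$ on $]-\eps,0[$ which tends to $0$ at $-\eps$. It is analytic in $(\zeta,\lambda)$, and $X_s\to X_-$ as $\zeta\to0^-$, locally uniformly in $\lambda\in[1,\lambda_*[$.
\end{enumerate}
\end{lemma}

\subsubsection{Crossing the sonic point}

Let $1<\lambda<\lambda_*$. We write \eqref{ode} as $\zeta X'=Q(\zeta,X)$. The function $Q$ is holomorphic near $(0,X_-)$ and vanishes at this point, and
\begin{equation}\label{nu}
\nu:=\pt_XQ(0,X_-)=\frac{X_+}{X_-}-1=\frac{2X_+^2}{(1-q)\lambda^2\eps}-1=\frac{\nu_0}\eps+O(1)\quad\text{as }\eps\to0^+,
\end{equation}
with $\nu_0>0$. We take $\eps$ so small that $\nu>1$.

By the Poincar\'e--Dulac theorem \cite[Section 5]{IY}, the vector field $\zeta\pt_\zeta+Q\pt_X$ takes the form $x_1\pt_1+(\nu x_2+\varrho x_1^\nu)\pt_2$ in suitable local holomorphic coordinates, with $\varrho=0$ unless $\nu$ is an integer. The function $\zeta$ is an eigenfunction of this field for the eigenvalue $1<\nu$, so we may take $x_1=\zeta$. We normalise $x_2=\Phi(\zeta,X)$ by $\pt_X\Phi(0,X_-)=1$. Taking real parts of Taylor coefficients, we may assume that $\Phi$ and $\varrho$ are real.

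Along a solution which tends to $X_-$, we thus have $\Phi=\zeta^\nu(\mathrm{const}+\varrho\log\zeta)$. Consequently, $X_c$ and $X_s$ both extend to bounded holomorphic functions on a small half-disc $\{0<|\zeta|<r_0,\ 0\le\arg\zeta\le\pi\}$. There is a complex number $\mu=\mu(\eps)$ such that, on this half-disc,
\begin{equation}\label{mu}
\Phi(\zeta,X_c)-\Phi(\zeta,X_s)=\mu\,\zeta^\nu;\qquad\text{thus}\quad \mu=\lim_{\zeta\to0^+}\zeta^{-\nu}(X_c-X_s).
\end{equation}

\begin{lemma}\label{crit}
If $e^{i\pi\nu}\mu$ is a positive real number, then $X_c$ is holomorphic near $\zeta=0$, and $X_c>X_s$ for small $\zeta<0$.
\end{lemma}

\begin{proof}
For $\zeta<0$, the function $X_s$ is real and $\mu\zeta^\nu=e^{i\pi\nu}\mu|\zeta|^\nu>0$. Since $\Phi(\zeta,\cdot)$ is a real increasing local diffeomorphism, $X_c$ is real and larger than $X_s$ there. So $X_c$ is real on both sides of $0$. By Schwarz reflection, it extends to a punctured disc. It is bounded, so the singularity is removable.
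\end{proof}

The factor $e^{i\pi\nu}$ turns infinitely many times as $\eps\to0$. We must show that $\mu$ neither compensates this rotation nor vanishes too often. This is the purpose of the next three lemmas. We write
\[
\Omega=\{\eps\in\mathbb C:\ 0<|\eps|<\eps_1,\ |\arg\eps|<7\pi/12\}.
\]

\begin{lemma}\label{phase}
If $\eps_1$ is small enough, there are a bounded holomorphic function $f$ on $\Omega$ and a bounded continuous real function $\vartheta$ on $]0,\eps_1[$ such that, for $0<\eps<\eps_1$, the number $\mu(\eps)$ is a positive multiple of $e^{i\vartheta(\eps)}f(\eps)$.
\end{lemma}

\begin{lemma}\label{nonzero}
The function $\mu$ does not vanish identically on $]0,\eps_1[$.
\end{lemma}

\begin{lemma}\label{PL}
Let $f\not\equiv0$ be bounded and holomorphic on $\Omega$. There are real intervals $I_j$, whose left endpoints and lengths tend to $+\infty$, on which $\omega\mapsto f(1/\omega)$ does not vanish and has an argument of oscillation at most $\pi$.
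\end{lemma}

\subsubsection{Proof of Proposition \ref{profile}}

\paragraph{Choice of $\lambda$.}
Let $1/\eps=\omega\in I_j$. By \eqref{nu} and Lemmas \ref{phase}--\ref{PL}, the number $e^{i\pi\nu}\mu$ is non-zero. It has a continuous argument of the form $\pi\nu_0\omega+C_j+O(1)$, where $C_j$ is constant and the error is bounded uniformly in $j$. For large $j$, this argument takes a value in $2\pi\mathbb Z$. So Lemma \ref{crit} applies to a sequence $\eps\to0$. We fix such an $\eps$ and write $X=X_c$.

\paragraph{Continuation to $\zeta=-\infty$.}
For $\zeta<0$, equation \eqref{ode} reads
\[
(1-\zeta)(X^2)'=F(X)+G(X)/|\zeta| .
\]
The right-hand side is positive for $X>\max(\lambda,X_+)$. Hence $X$ stays bounded above as $\zeta$ decreases. On $]-\eps,0[$ we have $X>X_s>0$. The function $X$ has a limit at $-\eps$, which is positive by the uniqueness in Lemma \ref{real}. So $X$ continues to some $\zeta_1<-\eps$. By \eqref{axis}, the right-hand side is negative for small $X$, uniformly in $\zeta\le\zeta_1$. Therefore $X$ exists on $]-\infty,1]$, and it is analytic, bounded, and bounded below by some $X_0>0$.

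\paragraph{Return to the profile.}
The formula $\log r=\int_1^z dz/(2Xz)$ defines an analytic diffeomorphism of $]0,\infty[$. Near $z=0$, $X=1+O(z)$ is analytic, so $z/r^2$ is a positive analytic function of $r^2$. We define $\bar c$, $h$ and $\overline U$ by \eqref{vars} and \eqref{kappa}. Then $\bar c>0$ and $h$ are analytic functions of $r^2\ge0$, and \eqref{prof} holds. By \eqref{h}, $h(0)=(\lambda-1)/d$, so $\overline U\not\equiv0$.

For $r\ge1$ we have $z\ge r^{2X_0}$. By \eqref{DX},
\[
D(X-\lambda)=-\big(qX+(1-q)\lambda\big)(X-\lambda)+G(X)/\zeta .
\]
Hence $X-\lambda$ and all its $D$-derivatives are $O(r^{-\eta})$ at infinity, for some $\eta>0$. Moreover,
\[
D\log(r^{\lambda-1}\bar c)=\lambda-X,\qquad D(r^\lambda h)=q(\lambda-X)\,r^\lambda h+r^\lambda(1-X)/z .
\]
So $r^{\lambda-1}\bar c$ has a positive limit, $z\asymp r^{2\lambda}$, and $r^\lambda h$ has a finite limit. All the $D$-derivatives of $r^{\lambda-1}\bar c$ and $r^\lambda h$ tend to $0$. This gives \eqref{rep}, and the convergence of $V_T(t)$ to $V_\infty$ in $C^\infty_{\rm loc}(\R^d\setminus\{0\})$. The time derivatives converge by the equation. \qed

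\subsection{General case}

We fix a profile. By \eqref{rep}, the sound speed of the solution $V_1(t,\xi)=(1-t)^{-\Lambda}\overline W(\xi/(1-t)^\beta)$ of the limit system is at most $c_0|\xi|^{1-\lambda}$. We fix $R\ge3+2\lambda$ such that
\begin{equation}\label{R}
c_0(R-3)^{1-\lambda}\le1/2 .
\end{equation}

\subsubsection{Local stability away from the centre}

For $0\le t\le1$, let $\mathcal K_t=\{R-3+t\le|\xi|\le R-t\}$.

\begin{proposition}\label{loc}
Let $m>1+d/2$ be an integer. There are $\eta_0,\tau_1,C>0$ with the following property. Let $0<\tau\le\tau_1$ and $0\le t_1<t_2\le1$. Let $W$ be a smooth solution of \eqref{Etau} on $\{t_1\le t<t_2,\ \xi\in\mathcal K_t\}$, such that $\eta:=\|(W-V_1)(t_1)\|_{H^m(\mathcal K_{t_1})}\le\eta_0$. Then
\[
\|(W-V_1)(t)\|_{H^m(\mathcal K_t)}\le C(\eta+\tau^{\delta_0})\qquad(t_1\le t<t_2),
\]
and every derivative of $W$ is bounded on this set.
\end{proposition}

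\begin{proof}
The function $V_1$ is smooth, with positive pressure, on the compact set $\{0\le t\le1,\ \xi\in\mathcal K_t\}$. The difference $w=W-V_1$ satisfies
\[
\pt_tw+\sum_jA_j^\tau(W)\pt_jw=-\sum_j\big(A_j^\tau(W)-A_j^0(V_1)\big)\pt_jV_1 .
\]
We differentiate up to $m$ times and use the symmetriser $S^\tau(W)$. As long as $\|w\|_{H^m}$ and $\tau$ are small, the characteristic speeds are less than $1$ by \eqref{R}, so the lateral boundary terms have the good sign. By the Moser inequalities and Proposition \ref{sym}, the energy $E\asymp\|w\|^2_{H^m(\mathcal K_t)}$ satisfies $E'\le C(E+\tau^{2\delta_0})$. Gronwall's lemma and a continuity argument give the estimate. Since $W$ is then bounded in $C^1$, the same computation bounds the Sobolev norms of all orders.
\end{proof}

\subsubsection{The truncated problem}

Let now $\tau=T-t=e^{-\sigma}$ and $W(\sigma,\xi)=\tau^\Lambda V(t,\tau^\beta\xi)$. The system \eqref{euler} becomes
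\begin{equation}\label{ss}
\pt_\sigma W+\Lambda W+\sum_j\big(\beta\xi_j+A_j^\tau(W)\big)\pt_jW=0,\qquad\sigma\ge\sigma_0=-\log T .
\end{equation}
All the characteristics leave the ball $B(0,R)$, so we are free to modify the equation outside it. We embed $B(0,R+3)$ in a flat torus $\T$. We extend $\overline W$ from $B(0,R+2)$ to a smooth function on $\T$, with positive pressure and zero entropy. Let $\chi,\chi_1:\T\to[0,1]$ be smooth, with
\[
\chi=1\text{ on }B(0,R+1),\qquad \operatorname{supp}\chi\subset B(0,R+2),
\]
\[
\chi_1=0\text{ on }B(0,R),\qquad\chi_1=1\text{ outside }B(0,R+1).
\]
Given $J>0$, we consider on $\T$ the symmetrisable system
\begin{multline}\label{trunc}
\pt_\sigma w=-J\chi_1w-\chi\Big[\Lambda w+\sum_j\big(\beta\xi_j+A_j^\tau(\overline W+w)\big)\pt_jw\\
+\sum_j\big(A_j^\tau(\overline W+w)-A_j^0(\overline W)\big)\pt_j\overline W\Big].
\end{multline}
If $w$ is a solution, then $\overline W+w$ solves \eqref{ss} on $B(0,R)$.

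We write \eqref{trunc} as $\pt_\sigma w=Lw+\mathcal N$, where $L$ is the linearisation at $w=0$, $\tau=0$. With $w=(w_p,w_u,w_s)$ and $g=\overline P^{1+1/\gamma}$, we have
\[
Lw=-\chi\big(\beta\xi\cdot\nabla w+\mathcal Aw+M_0(\xi)w\big)-J\chi_1w,\qquad \mathcal Aw=(g\dv w_u,\nabla w_p,0),
\]
where $M_0$ is a smooth matrix. The remainder has the form
\[
\mathcal N=-\sum_jE_j\pt_jw+\mathcal N_0,\qquad E_j=\chi\big(A_j^\tau(\overline W+w)-A_j^0(\overline W)\big).
\]
Let $m>1+d/2$, and assume that $\mathfrak e:=\|w\|_{H^m}+\tau^{\delta_0}$ is small. Proposition \ref{sym} and Taylor's formula give
\begin{equation}\label{N}
\|E_j\|_{H^m}\le C\mathfrak e,\qquad \|\mathcal N_0\|_{H^m}+\|\mathcal N\|_{H^{m-1}}\le C\big(\|w\|_{H^m}^2+\tau^{\delta_0}\big).
\end{equation}

\subsubsection{Energy estimates}

We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\T)$ with the weight $S^0(\overline W)=\Diag(1/g,1,\dots,1)$. We differentiate the equation with the operator $\cD$ defined by
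\[
(\cD w)_p=g\Delta w_p,\qquad (\cD w)_s=g\Delta w_s,
\]
\[
(\cD w)_{u,i}=\pt_i(g\dv w_u)+\sum_j\pt_j\big(g(\pt_jw_{u,i}-\pt_iw_{u,j})\big).
\]
Its principal part is the scalar operator $g\Delta$, so $\|w\|_{H^{2n}}\asymp\|\cD^nw\|+\|w\|$. The last sum is divergence free and vanishes when $w_u$ is a gradient. Therefore $\cD\mathcal A=\mathcal A\cD$.

\paragraph{Linear estimate.}

\begin{lemma}\label{lin}
There are an even integer $m>3+d/2$ and $J,C>0$ such that, for $2n\in\{m-2,m\}$ and smooth $w$,
\[
\langle\cD^nLw,\cD^nw\rangle\le-2\|\cD^nw\|^2+C\|w\|^2 .
\]
\end{lemma}

\begin{proof}
Let $w_n=\cD^nw$. An integration by parts gives
\[
\langle Lw_n,w_n\rangle\le C_0\|w_n\|^2-J\|\chi_1^{1/2}w_n\|^2,
\]
where $C_0$ does not depend on $n$ or $J$. Since the principal part of $\cD$ is scalar, $[\cD^n,L]$ has order $2n$, and its terms of order $2n$ do not involve $J$ or $M_0$. On $B(0,R+1)$ we have $g=\bar c^{\,2}$, so
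\[
[g\Delta,\xi\cdot\nabla]=(2g-\xi\cdot\nabla g)\Delta=2Xg\Delta .
\]
As $\cD$ commutes with $\mathcal A$, it follows that $[\cD^n,L]+2n\beta X\cD^n$ has order $2n-1$ on this ball. Outside it, $\chi_1=1$. Using $X\ge X_0$, we get
\begin{align*}
\langle\cD^nLw,w_n\rangle\le{}&(C_0-2n\beta X_0)\|w_n\|^2-J\|\chi_1^{1/2}w_n\|^2\\
&+C_n\|w\|_{H^{2n}}\|\chi_1^{1/2}w_n\|+C_{n,J}\|w\|_{H^{2n-1}}\|w_n\| .
\end{align*}
We first choose $m$ such that $(m-2)\beta X_0\ge C_0+4$. We then choose $J$ so large that the sum of the second and third terms is at most $\|w_n\|^2+\|w\|^2$. By interpolation, the last term is at most $\|w_n\|^2+C\|w\|^2$.
\end{proof}

From now on, $m$ and $J$ are fixed.

\paragraph{Nonlinear estimate.}
Let $w$ be a smooth solution of \eqref{trunc}, let $2n=m$, and set
\[
E=\int_\T Sw_n\cdot w_n\,d\xi,\qquad S=S^\tau(\overline W+w).
\]
We claim that, as long as $\mathfrak e$ is small enough,
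\begin{equation}\label{energy}
\frac{dE}{d\sigma}\le-2E+C\big(\|w\|^2+\tau^{2\delta_0}\big).
\end{equation}
Indeed, $\cD^nLw=-\sum_j\overline A_j\pt_jw_n+\mathcal Qw$, where $\overline A_j=\chi(\beta\xi_j+A_j^0(\overline W))$ and $\mathcal Q$ is a fixed operator of order $m$. By \eqref{N} and the Moser commutator inequality,
\[
\pt_\sigma w_n=-\sum_j(\overline A_j+E_j)\pt_jw_n+\mathcal Qw+O_{L^2}\big(\mathfrak e\|w\|_{H^m}+\tau^{\delta_0}\big).
\]
The matrices $S(\overline A_j+E_j)$ and $S^0(\overline W)\overline A_j$ are symmetric, and they differ by $O(\mathfrak e)$ in $C^1$. Moreover, $S-S^0(\overline W)$ and $\pt_\sigma S$ are $O(\mathfrak e)$ in $L^\infty$. Integrating by parts, we find
\[
\frac12\frac{dE}{d\sigma}=\langle\cD^nLw,w_n\rangle+O\big(\mathfrak e\|w\|_{H^m}^2+\tau^{\delta_0}\|w\|_{H^m}\big),
\]
and \eqref{energy} follows from Lemma \ref{lin}.

\subsubsection{Global existence for the truncated problem}

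The operator $L$ is symmetrisable, so it generates a strongly continuous group on each $H^k(\T)$. Let $\mathcal H=H^{m-2}(\T)$, with the norm $\|w\|_{\mathcal H}^2=\|\cD^{m/2-1}w\|^2+\|w\|^2$. Lemma \ref{lin} and the boundedness of the group on $L^2$ for $0\le\sigma\le1$ give
\[
\|e^Lw\|_{\mathcal H}\le e^{-2}\|w\|_{\mathcal H}+C\|w\| .
\]
The embedding $\mathcal H\subset L^2$ is compact, so $C\|w\|\le e^{-2}\|w\|_{\mathcal H}$ on a closed subspace of finite codimension. Thus $e^L$ is the sum of an operator of finite rank and an operator of norm at most $2e^{-2}<e^{-1}$. The part of its spectrum of modulus at least $e^{-1}$ consists of finitely many eigenvalues of finite multiplicity.

We choose $\delta\in\,]0,\delta_0/2[$ such that no eigenvalue has modulus $e^{-\delta}$. Let $\Pi$ be the spectral projector associated with the eigenvalues of larger modulus, and let $N$ be its rank. This projector is real and commutes with the group. For some Euclidean structure on its range, and some $\eta_1>0$,
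\begin{equation}\label{split}
\|e^{\sigma L}(1-\Pi)\|_{\mathcal H\to\mathcal H}\le Ce^{-\delta\sigma}\quad(\sigma\ge0),\qquad
(L+\delta)y\cdot y\ge\eta_1|y|^2\quad(y\in\operatorname{Ran}\Pi).
\end{equation}
By density, there are $\tilde\varphi_1,\dots,\tilde\varphi_N\in C^\infty(\T)$ whose projections form a basis of $\operatorname{Ran}\Pi$. We set $\varphi_i=\chi\tilde\varphi_i$.

Since $m>d/2$, we have
\begin{equation}\label{Z}
\|\tau^\Lambda Z(\tau^\beta\cdot)\|_{H^m(B(0,R+2))}\le C\|Z\|_{H^m}\le CT\qquad(0<\tau\le1).
\end{equation}

\begin{proposition}\label{glob}
If $T$ is small enough, there are $|a_i|\le CT^\delta$ such that the solution of \eqref{trunc} with
\[
w(\sigma_0)=\chi\,T^\Lambda Z(T^\beta\cdot)+\sum_ia_i\tilde\varphi_i
\]
is global and smooth, and satisfies $\|w(\sigma)\|_{H^m}\le Ce^{-\delta\sigma}$.
\end{proposition}

\begin{proof}
We parametrise $(a_i)$ by $y_0=e^{\delta\sigma_0}\Pi w(\sigma_0)$, taken in the closed unit ball of $\operatorname{Ran}\Pi$. By \eqref{Z}, $|a_i|+\|w(\sigma_0)\|_{H^m}\le CT^\delta$. Let $y=e^{\delta\sigma}\Pi w$.

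Consider an interval starting at $\sigma_0$ on which $|y|\le1$ and $\|w\|_{H^m}\le e^{-2\delta\sigma/3}$. There, $\|\mathcal N\|_{\mathcal H}\le Ce^{-4\delta\sigma/3}$ by \eqref{N}. Duhamel's formula for $(1-\Pi)w$ and \eqref{split} give $\|w\|_{\mathcal H}\le Ce^{-\delta\sigma}$. Since $\delta<1$, the inequality \eqref{energy} then gives $\|w\|_{H^m}\le Ce^{-\delta\sigma}$. For large $\sigma_0$, this improves the assumed bound. So the solution exists and satisfies the stated estimate as long as $|y|\le1$.

At the first time when $|y|=1$, we have by \eqref{split}
\[
\frac12\frac d{d\sigma}|y|^2\ge\eta_1-Ce^{-\delta\sigma/3}>0 .
\]
Suppose that this time is finite for every $y_0$. It then depends continuously on $y_0$, and the value of $y$ at this time defines a retraction of the unit ball onto its boundary. This contradicts Brouwer's theorem.
\end{proof}

\subsubsection{Conclusion}

We decrease $\tau_1$ so that $\psi=1$ on $B(0,R\tau_1^\beta)$, and we set $R'=R-3/2$ and $r_1=R'\tau_1^\beta$. The pressure of $V_T$ is comparable to $\ell^{-\alpha}$, so it is as large as we wish for $|x|\le R\tau_1^\beta$ and $T\le\tau_1$, provided $\tau_1$ is small. We fix such a $\tau_1$, then take $T$ small and the $a_i$ given by Proposition \ref{glob}. The datum \eqref{data} is smooth and takes its values in a compact subset of the state space. Let $V$ be the maximal solution, $T_*$ its life span, and $T'=\min(T,T_*)$. We estimate $V$ for $t<T'$ in three regions.

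\paragraph{The core $|x|\le R(T-t)^\beta$.}
The functions $W$ and $\overline W+w$ solve \eqref{ss} on $B(0,R)$ and coincide at $\sigma_0$. On compact time intervals, their difference $Y$ satisfies
\[
\pt_\sigma Y+\sum_j\big(\beta\xi_j+A_j^\tau(\overline W+w)\big)\pt_jY=O(|Y|).
\]
On $|\xi|=R$, the symmetrised boundary matrix is positive, by \eqref{R} and $\beta R\ge2$. The $L^2$ energy estimate gives $Y=0$. Hence
\begin{equation}\label{core}
\|\tau^\Lambda V(T-\tau,\tau^\beta\cdot)-\overline W\|_{H^m(B(0,R))}\le C\tau^\delta\qquad(T-T'<\tau\le T).
\end{equation}

\paragraph{The region $R'(T-t)^\beta\le|x|\le r_1$.}
We define $\tau\in[T-t,\tau_1]$ by $|x|=R'\tau^\beta$, so that $\tau\asymp\ell$. The function
\[
W^\tau(t',\xi)=\tau^\Lambda V(T-\tau+\tau t',\tau^\beta\xi)
\]
solves \eqref{Etau} for $t_1\le t'<t_2$, where $t_1=\max(0,1-T/\tau)$ and $t_2=1-(T-T')/\tau$. The same rescaling transforms $V_T$ into $V_1$. We claim that
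\[
\|(W^\tau-V_1)(t_1)\|_{H^m(\mathcal K_{t_1})}\le C\tau^\delta .
\]
If $\tau\le T$, this is \eqref{core}. If $\tau>T$, the difference is
\[
\tau^\Lambda Z(\tau^\beta\xi)+(\tau/T)^\Lambda\sum_ia_i\varphi_i\big((\tau/T)^\beta\xi\big).
\]
The first term is bounded by \eqref{Z}. The second vanishes on $\mathcal K_{t_1}$ unless $(\tau/T)^\beta\le(R+2)/(R-3)$, so it is $O(T^\delta)$. This proves the claim, with $C$ independent of $\tau_1$.

Proposition \ref{loc} therefore applies, if $\tau_1$ was chosen small enough. The sphere $|\xi|=R'$ lies in the interior of every $\mathcal K_{t'}$. Together with \eqref{core}, this gives \eqref{asym} for $t<T'$, and the corresponding bound on the gradient.

\paragraph{The region $|x|\ge r_1$.}
On $\{|x|\ge r_1/2\}$, the difference $V(0)-V^\flat$ tends to $0$ in $H^m$ as $T\to0$. Let $M$ exceed the characteristic speeds near the values of $V^\flat$ on this set. The energy estimate in $\{|x|\ge r_1/2+Mt\}$ keeps $V$ in a compact subset of the state space, with bounded derivatives, during a time independent of $T$. For small $T$, this covers the whole region.

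\medskip
If $T_*<T$, these estimates show that $V$ stays in a compact subset of the state space and has a bounded gradient, which is impossible. So $T'=T$. By Proposition \ref{loc} and the last paragraph, all the derivatives of $V$ are bounded near each point $(T,x)$ with $x\ne0$, so $V$ extends smoothly there. The final assertions of Theorem \ref{main} follow from \eqref{asym} and \textbf{(H2)}. \qed

\section{Technical tools}\label{s4}

\subsection{Lemmas \ref{real} and \ref{nonzero}}

\begin{proof}[Proof of Lemma \ref{real}]
1. In the variable $z$, equation \eqref{ode} reads
\[
z\frac{dX}{dz}=\frac{(X-1)\big((2-q)X-d+q\big)+zF(X)}{2(1-z)X}.
\]
The right-hand side vanishes at $(z,X)=(0,1)$. Its $X$-derivative there is $1-d/2$, which is not a positive integer. By the Briot--Bouquet theorem \cite{Hi}, there is a unique holomorphic solution equal to $1$ at $z=0$, and it is holomorphic in $\lambda$. It satisfies $X_c=1+F(1)z/d+O(z^2)$. For $\lambda=1$, it is the constant $1$.

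Let $\lambda>1$. Then $X_-<X_c<1$ for $\zeta<1$ close to $1$. For $0<\zeta<1$, we have $(X^2)'=-F(1)/\zeta>0$ on the line $X=1$, and $(X^2)'=F(X_-)/(1-\zeta)<0$ on the line $X=X_-$. So $X_c$ stays strictly between these lines as $\zeta$ decreases, and it is analytic in $(\zeta,\lambda)$. Given $\eta>0$, the polynomial $G$ is negative on $[X_-+\eta,1]$. In this range, $X'\ge c_\eta/\zeta$ for small $\zeta$. Since $1/\zeta$ is not integrable, $X_c\to X_-$.

2. The graphs of positive solutions are orbits of
\[
\dot\zeta=2\zeta(1-\zeta)X,\qquad\dot X=\zeta F(X)-G(X).
\]
By \eqref{axis}, $(-\eps,0)$ is an equilibrium, with Jacobian determinant $-2\eps(1+\eps)(1-q)\lambda^2<0$. It is a saddle. The linearised first equation is $\dot\zeta=-2\eps(1+\eps)X$, so the stable direction has positive slope. A positive solution tending to $0$ at $-\eps$ is necessarily the upper branch of the stable manifold. This branch exists and depends analytically on $\lambda$.

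For $-\eps<\zeta<0$, we have $(X^2)'>0$ on $X=0$ and $(X^2)'\le0$ on $X=X_-$. So $X_s$ exists on $]-\eps,0[$, and $0<X_s\le X_-$. If $0<X\le X_--\eta$, then $G(X)\ge2\eta^2$, so $X'\ge c_\eta/|\zeta|$ for small $|\zeta|$, uniformly in $\lambda$. This gives the locally uniform convergence.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nonzero}]
Suppose that $\mu=0$ on $]0,\eps_1[$, and let $\lambda_1<\lambda_*$ correspond to $\eps=\eps_1/2$. On a circle $\zeta=re^{i\theta}$, equation \eqref{ode} reads $dX/d\theta=iQ(re^{i\theta},X)$. For $r=0$, the constant $X_->0$ is a solution. By Lemma \ref{real} and continuous dependence, there is $r_0>0$ such that, for all $r\le r_0$ and all $\lambda\in[1,\lambda_1]$, the solution equal to $X_s(-r)$ at $\theta=\pi$ exists for $0\le\theta\le\pi$.

Thus $X_s$ continues to a half-disc independent of $\lambda$, and $(X_c-X_s)(r_0)$ is an analytic function of $\lambda\in[1,\lambda_1]$. By \eqref{mu}, this function vanishes near $\lambda_1$. So it vanishes at $\lambda=1$. But there $X_c\equiv1$, and uniqueness for \eqref{ode} gives $X_s\equiv1$. This contradicts $X_s(-\eps)=0$.
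\end{proof}

\subsection{Lemma \ref{phase}}

\begin{proof}
\emph{Step 1: change of variables.}
We put $\lambda=\lambda_*(1+\eps)^{-1/2}$, with $\eps$ small and complex, and $X=(\zeta+\eps)Y$. By \eqref{axis}, equation \eqref{ode} becomes $\zeta(\zeta+\eps)Y'=H(\zeta,\eps,Y)$, where
\[
H=\frac{G_1+(1-2q)\lambda\zeta-(1-q)\lambda^2/Y-(2-q\zeta)(\zeta+\eps)Y}{2(1-\zeta)}-\zeta Y .
\]
At $\eps=0$ we have $G_1=2X_+>0$ and $2H(0,0,Y)=G_1-(d-q)/Y$. This function vanishes at a single point $Y_*>0$, and $k:=\pt_YH(0,0,Y_*)>0$.

For $\eps=0$, the function $Y_c=X_c/\zeta$ tends to $Y_*$ as $\zeta\to0^+$. Indeed, $\zeta Y_c\to0$ by Lemma \ref{real}, so
\[
2(1-\zeta)\zeta^2Y_c'=G_1-(d-q)/Y_c+o(1).
\]
Outside any neighbourhood of $Y_*$, and for small $\zeta$, the right-hand side has the sign of $Y_c-Y_*$ and stays away from $0$. The claim follows because $\zeta^{-2}$ is not integrable.

We write $y=Y-Y_*$ and $H=ky+H_1(\zeta,\eps,y)$. We fix $\eta\in\,]0,Y_*/2[$ and then $\rho_0>0$ so small that
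\begin{equation}\label{H1}
|H_1|\le k\eta/4,\quad|\pt_yH_1|\le k/4\qquad\text{for }|y|\le\eta,\ |\zeta|\le\rho_0,\ |\eps|\le\rho_0 .
\end{equation}
In this proof, $t$ is the complex variable defined by $\zeta=\eps/(e^{\eps t}-1)$, with $\zeta=1/t$ if $\eps=0$. Since $d\zeta/dt=-\zeta(\zeta+\eps)$, the equation is
\begin{equation}\label{yt}
\frac{dy}{dt}=-ky-H_1(\zeta(t),\eps,y).
\end{equation}
Let $\mathcal P=(2\pi i/\eps)\mathbb Z$. We have $|\zeta(t)|\le C(|\eps|+1/\operatorname{dist}(t,\mathcal P))$, with an absolute constant $C$. We fix $M$ large and then $\eps_1<\min(\rho_0,1/M)$ small, so that for $|\eps|\le\eps_1$:
\begin{itemize}
\item $|\zeta(t)|\le\rho_0$ whenever $\operatorname{dist}(t,\mathcal P)\ge M/2$;
\item the value at $t=M$ of $y_c=X_c/(\zeta+\eps)-Y_*$ is holomorphic in $\eps$, and $|y_c(M)|<\eta$.
\end{itemize}
By \eqref{H1}, the disc $|y|\le\eta$ is positively invariant for \eqref{yt} along any segment of direction $e^{i\theta}$, $|\theta|\le\pi/4$, on which $|\zeta|\le\rho_0$.

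\emph{Step 2: definition of $f$.}
We say that $\theta\in[-\pi/4,\pi/4]$ is admissible for $\eps$ if $|\theta+\arg\eps|<\pi/3$. For $\eps\in\Omega$, the admissible $\theta$ form a non-empty interval. Consider the ray
\[
\Gamma_\theta=\{-iM-le^{i\theta}:\ l\ge0\}.
\]
Its distance to $0$ is at least $M/\sqrt2$. If $\theta$ is admissible, its distance to the other points of $\mathcal P$ is at least $\pi/|\eps|-M\ge M$. So $|\zeta|\le\rho_0$ on $\Gamma_\theta$.

The solutions of \eqref{yt} on $\Gamma_\theta$ with $|y|\le\eta$ are the fixed points of
\[
(\mathcal T_\theta y)(t)=-e^{i\theta}\int_0^\infty\exp(-kle^{i\theta})\,H_1(\zeta,\eps,y)\big|_{t-le^{i\theta}}\,dl .
\]
By \eqref{H1}, $\mathcal T_\theta$ is a contraction of the ball of radius $\eta$ for the uniform norm. So there is exactly one such solution $y_s$. For fixed $\theta$, it is holomorphic in $\eps$, as a uniform limit of iterates.

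The value $y_s(-iM)$ does not depend on the admissible $\theta$. Indeed, if $\theta_1<\theta_2$ are admissible, then $\mathcal T_{\theta_1}$ is also a contraction on the functions bounded by $\eta$, continuous on the sector $\bigcup_{\theta_1\le\theta\le\theta_2}\Gamma_\theta$ and holomorphic inside it. Its fixed point solves \eqref{yt} on both boundary rays.

We continue $y_s$ along the segment from $-iM$ to $M$, where it stays in the disc $|y|\le\eta$, and we set
\[
f(\eps)=y_c(M)-y_s(M).
\]
This function is holomorphic on $\Omega$, and $|f|\le2\eta$.

\emph{Step 3: identification for real $\eps$.}
Let $0<\eps<\eps_1$. The map $\mathcal T_0$ is a contraction on the whole strip $-\pi/\eps\le\im t\le-M$, so $y_s$ extends holomorphically to it. Following the segments from $t-iM$ to $t+M$, for $t\ge0$, we extend it further to the half-strip
\[
\{\re t\ge M,\ -\pi/\eps\le\im t\le0\},
\]
still with $|y_s|\le\eta$. The image of this half-strip under $\zeta$ contains a small punctured upper half-disc centred at $0$.

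On the line $\im t=-\pi/\eps$, the variable $\zeta=-\eps/(1+e^{\eps\re t})$ runs through $]-\eps,0[$. There, $\mathcal T_0$ preserves real functions, so $y_s$ is real. Thus $(\zeta+\eps)(Y_*+y_s)$ is a positive solution of \eqref{ode} tending to $0$ at $-\eps$. It is therefore $X_s$, and its values for large real $t$ are those of the continuation used in \eqref{mu}.

\emph{Step 4: the argument of $\mu$.}
For real $t\ge M$, both $y_c$ and $y_s$ stay in the disc $|y|\le\eta$. Their difference $\Delta=y_c-y_s$ satisfies
\[
\frac{d\Delta}{dt}=-\tilde k(t)\Delta,\qquad\Delta(M)=f(\eps),\qquad\tilde k=k+\int_0^1\pt_yH_1(\zeta,\eps,y_c-l\Delta)\,dl .
\]
We have $\re\tilde k\ge3k/4$. Since $\zeta$, $\eps$ and $y_c$ are real,
\[
|\im\tilde k|\le C|\Delta|\le Ce^{-3k(t-M)/4},
\]
uniformly in $\eps$. Hence $\vartheta(\eps)=-\int_M^\infty\im\tilde k\,dt$ is bounded and continuous. Finally, $X_c-X_s=(\zeta+\eps)\Delta$. If $f(\eps)=0$, then $\mu=0$. If not, $\mu\ne0$ by \eqref{mu}, and
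\[
\frac{\mu}{|\mu|}=\lim_{t\to\infty}\frac\Delta{|\Delta|}=e^{i\vartheta}\frac f{|f|}.\qedhere
\]
\end{proof}

\subsection{Bounded holomorphic functions on a sector}

\begin{proof}[Proof of Lemma \ref{PL}]
Let $\hat f(\omega)=f(1/\omega)$. We may assume that $|\hat f|\le1$. We first show that
\begin{equation}\label{limsup}
\limsup_{\omega\to+\infty}\omega^{-1}\log|\hat f(\omega)|=0 .
\end{equation}
Otherwise, $|\hat f(\omega)|\le e^{-c\omega}$ for some $c>0$ and all large real $\omega$. Since $9\pi/16<7\pi/12$, the function $\phi(z)=\hat f(\omega_0+z^{9/8})$ is defined on $\re z\ge0$ if $\omega_0>0$ is large. For each $n>0$, the function $e^{nz}\phi(z)$ is of exponential type. It is bounded on the positive axis, and bounded by $1$ on the imaginary axis. The Phragm\'en--Lindel\"of principle, applied in the two quadrants and then in the half-plane, gives $|e^{nz}\phi(z)|\le1$. Letting $n\to\infty$, we get $\phi\equiv0$, a contradiction.

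We now use Backlund's classical method of counting the zeros of a real part. By \eqref{limsup}, there are $\omega_j\to+\infty$ with $\log|\hat f(\omega_j)|=o(\omega_j)$. The function
\[
\phi_j(\omega)=\hat f(\omega)/\hat f(\omega_j)+\overline{\hat f(\bar\omega)/\hat f(\omega_j)}
\]
is holomorphic for $|\omega-\omega_j|\le\omega_j/2$. It is bounded by $2/|\hat f(\omega_j)|$, and equal to $2$ at the centre. By Jensen's formula, it has $o(\omega_j)$ zeros in $|\omega-\omega_j|\le\omega_j/4$. So $[\omega_j,5\omega_j/4]$ contains an interval $I_j$ free of zeros, whose length tends to infinity. On $I_j$, the real part of $\hat f/\hat f(\omega_j)$ does not vanish, so $\hat f$ stays in an open half-plane whose boundary contains $0$.
\end{proof}

\end{document}
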